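\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumerate,a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\aleq}{\lesssim}
\newcommand{\supp}{\operatorname{supp}}

\title[Analytic level sets for the fractional $p$-Laplacian]{Analytic level sets and optimal regularity for the fractional $p$-Laplacian away from critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

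\begin{document}

\begin{abstract}
For all $s\in(0,1)$ and $p\in(1,\infty)$ we prove that the level sets of a fractional $p$-harmonic function are real analytic outside its critical set. The function itself is much less regular. For $sp>p-2$ it belongs there to the Zygmund class $\Z^{1+sp}$, and unless $p$ is an even integer this exponent cannot be improved, even for smooth exterior data.

We also identify the obstruction. Further H\"older regularity near a noncritical point $x_0$ is equivalent to H\"older continuity of a weighted distribution function of $u$ near the value $u(x_0)$, and solutions are $C^\infty$ near compact regular levels. The proofs rest on a partial hodograph transform which turns the fractional $p$-Laplacian into an analytic, uniformly elliptic operator.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Fix $s\in(0,1)$, $p\in(1,\infty)$ and open sets $\Omega\subset D\subset\R^n$, and put
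\[
 J(t)=|t|^{p-2}t,\qquad K(h)=|h|^{-n-sp},\qquad \sigma=sp-p+2 .
\]
This paper concerns the higher regularity of functions $u\in W^{s,p}_{loc}(\Omega)$ which satisfy $\int_D|u|^{p-1}(1+|y|)^{-n-sp}dy<\infty$ and, for all $\varphi\in C_c^\infty(\Omega)$,
\begin{equation}\label{eq:pde}
 \frac12\int_D\int_D J(u(x)-u(y))\,(\varphi(x)-\varphi(y))\,K(x-y)\,dx\,dy=\int_\Omega \big(f(x)+g(u)\big)\varphi\,dx .
\end{equation}
The data $f$ and $g$ are at least continuous. For $D=\R^n$ this is the weak form of $(-\Delta_p)^su=f+g(u)$, and $u$ is called \emph{$(s,p)$-harmonic} if moreover $f=g=0$. For $D=\Omega$ it is the regional equation. We call $x_0\in\Omega$ a \emph{regular point} if $u$ is $C^1$ near $x_0$ and $\nabla u(x_0)\ne0$. At such a point the linearized operator has order $\sigma$.

H\"older estimates for \eqref{eq:pde} were obtained in \cite{DKP,BLS}. H\"older continuity of the gradient was proved by Giovagnoli, Jesus and Silvestre \cite{GJS} for $p\ge2$ and $\sigma>0$, and in \cite{Zhang,BS} for $p<2$. Lee, Ok and Song \cite[Theorem 1.1]{LOS} cover the full range:
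\begin{equation}\label{eq:LOS}
 \text{for all $n,s,p$ there is $\alpha>0$ such that $(s,p)$-harmonic functions are $C^{1,\alpha}_{loc}$.}
\end{equation}
So for these functions every noncritical point is regular.

A classical $p$-harmonic function is real analytic near its noncritical points. The nonlocal counterpart of this fact was taken up by Fall, Mengesha, Schikorra and Yeepo \cite[Corollary 1.4]{FMSY}, following \cite{Fall}. For $p\geq2$ and $\sigma>0$ they view \eqref{eq:pde} near a regular point as a linear equation which is elliptic on a cone, and they aim at two derivatives. They leave open the case $p<2$, and whether one can bootstrap to $C^\infty$. The difficulty is that differentiating $J$ eventually produces a kernel which is singular on all of $\{u(x)=u(y)\}$.

We show that the answer depends on the direction. Along level sets the classical result survives, for all $s$ and $p$. Below, $\Z^\gamma$ is the Zygmund class, which is the usual H\"older class when $\gamma>0$ is not an integer.

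\begin{theorem}\label{th:analytic}
Let $n\ge2$, let $f$ be real analytic, and let $x_0$ be a regular point of a solution $u$ of \eqref{eq:pde}. Assume one of the following:
\begin{enumerate}[(a)]
\item $\sigma>0$ and $g\in\Z^{p-1}_{loc}(\R)$;
\item $\sigma\le0$, $g=0$, and $u\in C^{1,\alpha}$ near $x_0$ for some $\alpha>0$.
\end{enumerate}
Choose coordinates with $x_0=0$ and $\nabla u(0)$ parallel to $e_n$. Then there are $\rho>0$ and a bounded continuous function $\Psi(z,t)$, defined for $z\in\C^{n-1}$, $|z|<\rho$, and $|t-u(x_0)|<\rho$, and holomorphic in $z$, such that near $x_0$
\[
 u(x)=t\quad\Longleftrightarrow\quad x_n=\Psi(x',t).
\]
In particular the level sets of $u$ are real analytic hypersurfaces near $x_0$.
\end{theorem}

Case (a) includes the eigenvalue equation $(-\Delta_p)^su=\lambda J(u)$. Across level sets we have Schauder theory up to a finite order. The range $\sigma>0$ in the next three theorems contains all $p\le2$.

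\begin{theorem}\label{th:schauder}
Let $\sigma>0$, $0<\mu\le p-1$ and $\mu+\sigma>1$. If $f$ and $g$ are locally of class $\Z^\mu$, then $u\in\Z^{\mu+\sigma}$ near every regular point. In particular, $u\in\Z^{1+sp}$ there if $f$ and $g$ are locally of class $\Z^{p-1}$.
\end{theorem}

Whether one can go beyond $1+sp$ is not a local matter.

\begin{theorem}\label{th:criterion}
Let $\sigma>0$, let $p$ not be an even integer, let $f,g$ be smooth, and let $0<\beta<1$. Then $u\in\Z^{1+sp+\beta}$ near a regular point $x_0$ if and only if there is $C$ such that
\begin{equation}\label{eq:slab}
 \int_{\{y\in D:\ |u(y)-t|<\eps\}}\frac{dy}{(1+|y|)^{n+sp}}\le C\eps^\beta
 \qquad\text{for all $\eps>0$ and all $t$ near $u(x_0)$.}
\end{equation}
\end{theorem}

Condition \eqref{eq:slab} involves $x_0$ only through $u(x_0)$. Hence regularity of this order at one regular point implies it at every regular point of the same level, however distant. Likewise a plateau of $u$ anywhere in $D$ creates a singularity at all regular points of its level. If the whole level is well behaved, the bootstrap does not stop.

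\begin{theorem}\label{th:smooth}
Let $\sigma>0$ and let $f,g$ be smooth.
\begin{enumerate}[(i)]
\item If $p$ is an even integer, then $u$ is $C^\infty$ on the set of regular points.
\item Let $I$ be an open interval such that, up to a null set, $\{y\in D:u(y)\in I\}$ is contained in a compact set of regular points. Then $u$ is $C^\infty$ near every regular point $x_0$ with $u(x_0)\in I$.
\end{enumerate}
\end{theorem}

For instance, (ii) applies near every nonzero regular value of a solution $u\in C(\R^n)\cap C^1(\Omega)$ which vanishes outside a bounded set $\Omega$. For $(s,p)$-harmonic functions the picture is the following.

\begin{corollary}\label{co:harmonic}
Let $u$ be $(s,p)$-harmonic in $\Omega$, and let $\Omega_*=\{x\in\Omega:\nabla u(x)\ne0\}$.
\begin{enumerate}[(i)]
\item For $n\ge2$ and all $s,p$, every nonempty set $\{u=t\}\cap\Omega_*$ is a real analytic hypersurface. Each of its connected components is either contained in the singular support of $u$ or disjoint from it.
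\item If $sp>p-2$, then $u\in\Z^{1+sp}_{loc}(\Omega_*)$.
\item Let $sp>p-2$ and let $p$ not be an even integer. There is a bounded $(s,p)$-harmonic function in $B_1$, whose exterior datum is smooth with bounded derivatives of all orders, such that $\Omega_*\neq\emptyset$ and $u$ is of class $\Z^\gamma$ near no point of $\Omega_*$, for any $\gamma>1+sp$.
\end{enumerate}
\end{corollary}

Thus the $C^2$ regularity considered in \cite{FMSY} holds when $\sigma>0$ and $sp>1$, also for $p<2$. When $sp<1$ it fails in general for local solutions. We use \eqref{eq:LOS} only in the proof of Corollary~\ref{co:harmonic}. We do not determine the optimal regularity at critical points. For $\sigma\le0$ we prove only the statements on level sets; in that range $(s,p)$-harmonic functions are $C^{1,\min\{p-2,1\}}$ by \cite{LOS}.

The main idea is to take $t=u(x)$ as an independent variable. Then $J$ is evaluated at a difference of coordinates, and the unknown enters only through $K$, which is analytic. One integration by parts leads to the equation
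\[
 \mathrm{P.V.}\int |h_n|^{p-2}\int_0^{w(\xi+h)-w(\xi)}K(h+re_n)\,dr\,dh=\text{far-field terms}
\]
for $w=\Psi-t$. The singular factor is now a fixed weight with integrable angular part, and it is never differentiated. All remaining roughness lies in the far field, which is analytic in $x$ but only $\Z^{p-1}$ in $t$. This accounts for the exponent $p-1+\sigma=1+sp$.

Several ingredients have precedents. The partial hodograph transform is classical \cite{KN}, and Constantin and Escher \cite{CE} used it to obtain analytic streamlines for water waves with rough vorticity. The transformed operator resembles the nonlocal mean curvature of a graph \cite{BFV}. We obtain analyticity by Angenent's parameter trick \cite{Ang}, with truncated translations as in \cite{EPS,KRS}. For linear theory with rough angular kernels see \cite{DK,RS}. The weight $|h_n|^{p-2}$ appears in the large-slope limit of \cite{Zhang}, and the monotonicity of the far field in $t$ is a key tool in \cite{LOS} for $\sigma\le0$.

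Section~\ref{s:model} treats the model operator. In Section~\ref{s:local} we transform the equation and prove a local gain of regularity. Section~\ref{s:analytic} deals with analyticity. The theorems are proved in Section~\ref{s:proofs}, and the corollary in Section~\ref{s:app}.

\section{The model operator in Zygmund spaces}\label{s:model}

Let $(\Delta_j)_{j\ge0}$ be the inhomogeneous Littlewood--Paley blocks. For $\gamma\in\R$, the space $\Z^\gamma=B^\gamma_{\infty,\infty}$ has the norm $\|F\|_\gamma=\sup_j2^{j\gamma}\|\Delta_jF\|_\infty$. We say that $F\in\Z^\gamma$ near a point if $\zeta F\in\Z^\gamma$ for some cutoff $\zeta$ equal to $1$ near that point. We write
\[
 \delta_hF=F(\cdot+h)-F,\qquad [h]=\min\{|h|,1\},\qquad \hat h=h/|h| .
\]
The following facts are standard, see \cite{BCD,Tr} and, for the last one, \cite{BL,St}.
\begin{enumerate}[(Z1)]
\item $\|\delta_hF\|_{\gamma-\lambda}\aleq[h]^\lambda\|F\|_\gamma$ for $0\le\lambda\le1$. Conversely, if $\gamma>0$, $0<\lambda<1$, $F\in\Z^\gamma$ and $\|\delta_hF\|_\gamma\aleq|h|^\lambda$ for small $h$, then $F\in\Z^{\gamma+\lambda}$.
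\item $\|FG\|_\gamma\aleq\|F\|_\gamma\|G\|_\infty+\|F\|_\infty\|G\|_\gamma$ for $\gamma>0$.
\item If $\gamma>1$ and $0<\mu\le\gamma$, then $F\mapsto F\circ\Phi$ is locally bounded on $\Z^\mu$ for every map $\Phi$ of class $\Z^\gamma$. The inverse of a local diffeomorphism of class $\Z^\gamma$ is of class $\Z^\gamma$.
\end{enumerate}

Fix an odd nondecreasing function $\tilde J$ which is smooth away from $0$, equals $J$ on $[-4,4]$, and is constant on $[5,\infty)$. Set
\[
 \nu(dh)=\tilde J'(h_n)K(h)\,dh .
\]
This measure is even and finite on $\{|h|>1\}$. On $B_1$ its density is $(p-1)|\hat h_n|^{p-2}|h|^{-n-\sigma}$, and $|\hat h_n|^{p-2}$ is integrable on the sphere because $p>1$. Let
\[
 \vartheta=\tfrac12\max\{\sigma,0\}\in[0,1),\qquad \ell_j=1+\nu(\{|h|>2^{-j}\}),
\]
and let $Y^\gamma$ be the space with norm $\sup_j2^{j\gamma}\ell_j^{-1}\|\Delta_jF\|_\infty$. Then $Y^\gamma=\Z^{\gamma-\sigma}$ for $\sigma>0$ and $Y^\gamma=\Z^\gamma$ for $\sigma<0$, while $\ell_j\approx1+j$ for $\sigma=0$.

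For a continuous function $G_h(\xi)$ of $\xi\in\R^n$ and $h\ne0$, with $|G_h|\aleq[h]^\vartheta$, define
\[
 \langle\D G,\varphi\rangle=\frac12\iint G_h(\xi)\,\delta_h\varphi(\xi)\,\nu(dh)\,d\xi,
 \qquad \LL_bv=\D(b_h\,\delta_hv),\qquad L=\LL_1 .
\]
We call $\gamma$ \emph{admissible} if $\gamma>1$, or if $\sigma>0$ and $\gamma=\vartheta$. Put $X_\gamma=\Z^{\gamma-\vartheta}$ in the first case and $X_\gamma=L^\infty$ in the second. The coefficients $b$ are taken from the space $\A_\gamma$ of continuous complex-valued functions with finite norm
\[
 \|b\|_{\A_\gamma}=\sup_{h\ne0}\Big(\|b_h\|_\infty+[h]^{1-\vartheta}\|b_h\|_{X_\gamma}\Big).
\]
By (Z2) this is a Banach algebra, up to an equivalent norm. It contains the components of $\hat h$. It also contains $\chi(\xi)$ and $\chi(\xi+h)$ for $\chi\in C_c^\infty$.

\begin{theorem}\label{th:model}
Let $\gamma$ be admissible. There is $\eps_1=\eps_1(n,s,p,\gamma)>0$ such that the following hold.
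\begin{enumerate}[(i)]
\item $\|\LL_bv\|_{Y^\gamma}\aleq\|b\|_{\A_\gamma}\|v\|_\gamma$.
\item If $\|b-1\|_{\A_\gamma}\le\eps_1$, then $1+\LL_b:\Z^\gamma\to Y^\gamma$ is an isomorphism, and the norm of its inverse is bounded independently of $b$.
\item If in addition $\sigma>0$ and $0<\kappa<\min\{\vartheta,1-\vartheta\}$, then for $\zeta\in C_c^\infty$ and $v\in\Z^\gamma$,
\[
 \|\zeta v\|_\gamma\le C(\zeta,\kappa)\big(\|\zeta\LL_bv\|_{\gamma-\sigma}+\|v\|_{\gamma-\kappa}\big).
\]
\end{enumerate}
\end{theorem}

The proof uses two lemmas.

\begin{lemma}\label{la:div}
If $\gamma$ is admissible and $\|G_h\|_{X_\gamma}\le[h]^\vartheta$ for all $h$, then $\|\D G\|_{Y^\gamma}\aleq1$.
\end{lemma}
\begin{proof}
We have $\Delta_j\D G=\frac12\int\delta_{-h}\Delta_jG_h\,\nu(dh)$. By Bernstein's inequality,
\[
 \|\Delta_j\D G\|_\infty\aleq2^{-j(\gamma-\vartheta)}\int\min\{2^j|h|,1\}\,[h]^\vartheta\,\nu(dh)\aleq2^{-j\gamma}\ell_j .
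\]
For $\sigma>0$ the last step uses $\sigma-1<\vartheta<\sigma$.
\end{proof}

\begin{lemma}\label{la:iso}
If $\gamma$ is admissible, then $1+L:\Z^\gamma\to Y^\gamma$ is an isomorphism.
\end{lemma}
\begin{proof}
Boundedness follows from Lemma~\ref{la:div} and (Z1). The symbol of $L$ is $\psi(\omega)=\int(1-\cos\omega\cdot h)\,\nu(dh)$. By the L\'evy--Khintchine theorem, $(1+\psi)^{-1}=\int_0^\infty e^{-\tau(1+\psi)}d\tau$ is the Fourier transform of a probability measure $\Pi$. It suffices to show, for large $j$, that
\begin{equation}\label{eq:resolvent}
 \|\Pi*F\|_\infty\aleq\ell_j^{-1}\|F\|_\infty\qquad\text{if $F$ has spectrum in $\{|\omega|\approx2^j\}$,}
\end{equation}
because then $F\mapsto\sum_j\Pi*\Delta_jF$ is a bounded inverse.

Let $\sigma>0$, and let $\psi_0$ be the symbol associated with the measure $J'(h_n)K(h)\,dh$. It is homogeneous of degree $\sigma$ and positive away from $0$. For $\phi\in C_c^\infty$ we have $\phi\psi_0\in\mathcal FL^1$, since second differences of $\check\phi$ are $O([h]^2)$ in $L^1$. Wiener's lemma gives $\phi/\psi_0\in\mathcal FL^1$ whenever $0\notin\supp\phi$. By scaling, the norm of $\phi(2^{-j}\cdot)/\psi_0$ in $\mathcal FL^1$ is $C2^{-j\sigma}$. Moreover $\psi_0-\psi$ is the Fourier transform of a finite measure, and hence so is
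\[
 \frac{\psi_0}{1+\psi}=1+(\psi_0-\psi-1)\hat\Pi .
\]
This proves \eqref{eq:resolvent}.

Let $\sigma\le0$, so that $p>2$. With $\nu_j=1_{\{|h|>2^{-j}\}}\nu$ and $v=\Pi*F$ we have
\[
 F=(1+L)v=\ell_jv-\nu_j*v-\int_{|h|\le2^{-j}}\delta_hv\,\nu(dh).
\]
The last term is $O(2^{j\sigma})\|v\|_\infty$. As $v$ has spectrum in an annulus,
\[
 \|\nu_j*v\|_\infty\aleq2^{-j}\|\nabla\nu_j\|_{TV}\|v\|_\infty .
\]
Since $\tilde J''$ is integrable, $\|\nabla\nu_j\|_{TV}\aleq1+2^{j(1+\sigma)}+\int_{2^{-j}}^1r^{-2-\sigma}dr$. So both error terms are $o(\ell_j)\|v\|_\infty$ as $j\to\infty$, and \eqref{eq:resolvent} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:model}]
For $\gamma>1$, (Z1) and (Z2) give
\[
 \|b_h\delta_hv\|_{X_\gamma}\aleq\|b_h\|_\infty[h]^\vartheta\|v\|_\gamma+\|b_h\|_{X_\gamma}[h]\|\nabla v\|_\infty\aleq[h]^\vartheta\|b\|_{\A_\gamma}\|v\|_\gamma .
\]
For $\gamma=\vartheta$ the same bound is immediate. So (i) follows from Lemma~\ref{la:div}, and (ii) follows from (i), Lemma~\ref{la:iso} and a Neumann series.

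For (iii), the identity $\delta_h(\zeta v)\delta_h\varphi-\delta_hv\,\delta_h(\zeta\varphi)=v\,\delta_h\zeta\,\delta_h\varphi-\varphi\,\delta_h\zeta\,\delta_hv$ yields
\[
 \LL_b(\zeta v)-\zeta\LL_bv=\D(v\,b_h\delta_h\zeta)-\frac12\int b_h\,\delta_h\zeta\,\delta_hv\,\nu(dh).
\]
We have $\|b_h\delta_h\zeta\|_{X_\gamma}\aleq[h]^\vartheta$, $\|b_h\delta_h\zeta\|_\infty\aleq[h]$, and $\|v\|_{X_\gamma}\aleq\|v\|_{\gamma-\kappa}$. By Lemma~\ref{la:div}, the first term on the right is bounded in $\Z^{\gamma-\sigma}$ by $C\|v\|_{\gamma-\kappa}$. For the second,
\[
 \|b_h\,\delta_h\zeta\,\delta_hv\|_{X_\gamma}\aleq[h]^{1+\vartheta-\kappa}\|v\|_{\gamma-\kappa}.
\]
Here we used $\|\delta_hv\|_{X_\gamma}\aleq[h]^{\vartheta-\kappa}\|v\|_{\gamma-\kappa}$ and, if $\gamma>1$, also (Z2) and $\|\delta_hv\|_\infty\aleq[h]^{1-\kappa}\|v\|_{\gamma-\kappa}$. Since $1+\vartheta-\kappa>\sigma$, the integral converges in $X_\gamma\subset\Z^{\gamma-\sigma}$. It remains to apply (ii) to $\zeta v$.
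\end{proof}

We can now define the nonlinear operator. For real $w\in C^1$ with $\|w\|_{C^1}\le\frac12$, let $dw=\delta_hw/|h|$ and
\begin{equation}\label{eq:N}
 \NN(w)=\LL_bw,\qquad b=\int_0^1K(\hat h+r\,dw\,e_n)\,dr .
\end{equation}
Equivalently,
\begin{equation}\label{eq:Nweak}
 \langle\NN(w),\varphi\rangle=\frac12\iint\tilde J'(h_n)\int_0^{\delta_hw(\xi)}K(h+re_n)\,dr\ \delta_h\varphi(\xi)\,dh\,d\xi .
\end{equation}
By (Z1), $\|dw\|_{\A_\gamma}\aleq\|w\|_\gamma$ for $\gamma>1$. For $\sigma>0$ also $\|dw\|_{\A_\vartheta}\aleq\|w\|_{C^1}$. The binomial series shows that
\begin{equation}\label{eq:binomial}
 z\mapsto K(\hat h+z):=(1+2\hat h\cdot z+z\cdot z)^{-\frac{n+sp}2}
\end{equation}
is holomorphic from a neighborhood of $0$ in $\A_\gamma^n$ to $\A_\gamma$, with value $1$ at $0$. In particular, $\|\NN(w)\|_{Y^\gamma}\aleq\|w\|_\gamma$ if $\gamma>1$ and $\|w\|_\gamma$ is small.

\section{Local estimates}\label{s:local}

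Let $x_0$ be a regular point and let $u\in\Z^\gamma$ near $x_0$ for some $\gamma\ge1$. When $\gamma=1$, this assumption and the norm $\|w\|_\gamma$ below refer to $C^1$. Rigid motions and affine changes of $u$ preserve the form of \eqref{eq:pde}. So we may assume $x_0=0$, $u(0)=0$ and $\nabla u(0)=e_n$.

Near $0$ the inverse of $x\mapsto(x',u(x))$ has the form $\xi\mapsto\xi+w^0(\xi)e_n$, where $w^0\in\Z^\gamma$, $w^0(0)=0$ and $\nabla w^0(0)=0$. For small $r>0$ we replace $u$ by $u(r\,\cdot)/r$, changing $\Omega,D,f,g$ accordingly. Fix $\chi_1\in C_c^\infty(B_3)$ equal to $1$ on $B_2$, and put
\[
 w=\chi_1\,w^0(r\,\cdot)/r,\qquad \Phi(\xi)=\xi+w(\xi)e_n,\qquad U=(\Phi^{-1})_n .
\]
Then $\|w\|_\gamma\to0$ as $r\to0$. For $\gamma>1$ this holds because the rescaled function tends to $0$ uniformly on $B_4$, and its finite-difference seminorm of order $\gamma$ there is $O(r^{\gamma-1})$. We always take $r$ so small that $B_4\subset\Omega$ and $\|w\|_\gamma$ is below the constants, depending on $n,s,p,\gamma$, which are needed in the arguments. In particular $\Phi$ is a diffeomorphism of $\R^n$, and $U=u$ on $B_{3/2}$. We refer to this as the \emph{normalization of order $\gamma$}.

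\subsection{Rewriting the equation via the hodograph transform}

Fix $\chi_0\in C_c^\infty(B_{3/2})$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $B_1$. For $|x|<\frac12$ and $|t|<1$ define the far fields
\begin{align*}
 T(x,t)&=\int_DJ(t-u(y))\,(1-\chi_0(y))\,K(x-y)\,dy,\\
 \tilde T(x,t)&=\int_{\R^n}\tilde J(t-U(y))\,(1-\chi_0(y))\,K(x-y)\,dy .
\end{align*}

\begin{proposition}\label{pr:hodograph}
Let $R(x,t)=T(x,t)-\tilde T(x,t)-f(x)-g(t)$. Then, in the sense of distributions,
\begin{equation}\label{eq:hodograph}
 \NN(w)(\xi)=R(\Phi(\xi),\xi_n)\qquad\text{in }B_{1/4}.
\end{equation}
\end{proposition}
\begin{proof}
For small $v\in C_c^1(B_3)$ let $\Phi^v=\mathrm{id}+ve_n$, $U^v=((\Phi^v)^{-1})_n$, and
\begin{align*}
 E(v)&=\frac1{2p}\int_{B_1}\int_{B_1}|U^v(x)-U^v(y)|^pK(x-y)\,dx\,dy,\\
 T^v(x,t)&=\int_{\R^n\setminus B_1}\tilde J(t-U^v(y))K(x-y)\,dy .
\end{align*}
Fix $\varphi\in C_c^\infty(B_{1/4})$. For small $\tau$, the function $U^{v+\tau\varphi}-U^v$ lies in $C^1_c(B_{1/2})$. After division by $\tau$ it converges uniformly, as $\tau\to0$, to the function $\dot U$ given by
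\begin{equation}\label{eq:Udot}
 (\dot U\circ\Phi^v)\,(1+\partial_nv)=-\varphi .
\end{equation}

\emph{Step 1.} We claim that the derivative $E'(v)\varphi=\frac d{d\tau}E(v+\tau\varphi)|_{\tau=0}$ exists and that
\begin{equation}\label{eq:Eprime}
 E'(v)\varphi=\langle\NN(v),\varphi\rangle+\int T^v(\Phi^v(\xi),\xi_n)\,\varphi(\xi)\,d\xi .
\end{equation}
The set $Q=(\Phi^{v+\tau\varphi})^{-1}(B_1)$ does not depend on $\tau$. With $v_\tau=v+\tau\varphi$,
\[
 E(v_\tau)=\frac1{2p}\int_Q\int_Q|\xi_n-\eta_n|^pK\big(\Phi^{v_\tau}(\xi)-\Phi^{v_\tau}(\eta)\big)(1+\partial_nv_\tau(\xi))(1+\partial_nv_\tau(\eta))\,d\xi\,d\eta .
\]
The $\tau$-derivative of the integrand is $O(|\xi-\eta|^{p-n-sp})$. So $E'(v)\varphi$ exists. By dominated convergence, both sides of \eqref{eq:Eprime} are continuous under $C^1$ convergence of $v$. We may therefore assume that $v$ is smooth.

Since $J=\tilde J$ on $[-4,4]$, we then have
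\[
 E'(v)\varphi=\frac12\iint_{\R^{2n}}\tilde J(U^v(x)-U^v(y))(\dot U(x)-\dot U(y))K(x-y)\,dx\,dy-\int\dot U\,T^v(x,U^v)\,dx .
\]
By \eqref{eq:Udot}, the last term, with its sign, is the last term of \eqref{eq:Eprime}. In the double integral we substitute $x=\Phi^v(\xi)$ and $y=\Phi^v(\xi+h)$. By symmetry and \eqref{eq:Udot}, the double integral term is the limit as $\eps\to0$ of
\begin{equation}\label{eq:trunc}
 \int\varphi(\xi)\int_{|h|>\eps}\tilde J(h_n)\,K\big(h+\delta_hv(\xi)e_n\big)\,\big(1+\partial_nv(\xi+h)\big)\,dh\,d\xi .
\end{equation}
Let $P(\xi,h)=\int_0^{\delta_hv(\xi)}K(h+re_n)\,dr$. Then
\[
 K\big(h+\delta_hv\,e_n\big)\big(1+\partial_nv(\xi+h)\big)=K(h)+\partial_{h_n}P,\qquad P(\xi+h,-h)=-P(\xi,h).
\]
The term $\tilde J(h_n)K(h)$ is odd and drops out. We integrate the other term by parts in $h_n$; nothing arises at infinity because $P=O(K(h))$. Using the antisymmetry of $P$, we find that \eqref{eq:trunc} equals
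\[
 \frac12\iint_{|h|>\eps}\tilde J'(h_n)\,P\,\delta_h\varphi\,dh\,d\xi+\frac12\iint_{|h|=\eps}\tilde J(h_n)\,\hat h_n\,P\,\delta_h\varphi\,dS_h\,d\xi .
\]
The second term is $O(\eps^{p-sp})$, and the first tends to \eqref{eq:Nweak}. This proves \eqref{eq:Eprime}.

\emph{Step 2.} By density, \eqref{eq:pde} holds for test functions in $C_c^1(B_{1/2})$. For these it is the same equation with $D=B_1$ and the continuous right-hand side
\[
 F(x)=f(x)+g(u(x))-\int_{D\setminus B_1}J(u(x)-u(y))K(x-y)\,dy .
\]
Convexity of $|\cdot|^p$ gives $E(w+\tau\varphi)-E(w)\ge\int F\,(U^{w+\tau\varphi}-U)\,dx$. Dividing by $\tau$ and letting $\tau\to0$ from both sides, we obtain
\[
 E'(w)\varphi=\int F\dot U\,dx=-\int(F\circ\Phi)\,\varphi\,d\xi .
\]
Comparison with \eqref{eq:Eprime} gives $\NN(w)=-F\circ\Phi-T^w(\Phi,\xi_n)$. On $B_{3/2}\setminus B_1$ the integrands in $F$ and $T^w$ cancel. So we may insert the factor $1-\chi_0$ in both, which gives \eqref{eq:hodograph}.
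\end{proof}

\subsection{The far field}

For $\mu>0$, let $\OO^\mu$ be the class of functions which near $(0,0)\in\R^n\times\R$ have the form
\[
 S(x,t)=\sum_{k\in\mathbb N_0^n}x^kS_k(t),\qquad\|S_k\|_{\Z^\mu(\R)}\le C^{1+|k|}.
\]
By (Z2) and induction, $\|z^k\|_\mu\le C^{|k|}\|z\|_\infty^{|k|-1}\|z\|_\mu$ for $z\in(\Z^\mu)^n$ and $k\neq0$. Hence for $S\in\OO^\mu$ there is $\rho_0>0$ such that
\begin{equation}\label{eq:compose}
 z\mapsto S(z(\xi),\xi_n)\quad\text{is holomorphic from }\{z\in(\Z^\mu)^n:\|z\|_\infty<\rho_0\}\text{ to }\Z^\mu .
\end{equation}
Here $S$ is identified with its series. Since $\Phi(0)=0$, it follows that $S(\Phi(\xi),\xi_n)\in\Z^\mu$ near $0$ whenever $w\in\Z^\mu$.

\begin{lemma}\label{la:conv}
Let $m$ be a signed measure on $\R$ with $M=\int(1+|\tau|)^{p-1}d|m|<\infty$. Let $\mu>0$, and let $\eta\in C_c^\infty(\R)$ equal $1$ on $[-2\delta,2\delta]$. Then
\[
 \|J*m\|_{\Z^\mu(-\delta,\delta)}+\|\tilde J*m\|_{\Z^\mu(-\delta,\delta)}\aleq M+\|\eta m\|_{\mu-p}.
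\]
Conversely, if $p$ is not an even integer and $J*m\in\Z^\mu$ near $0$, then $m\in\Z^{\mu-p}$ near $0$.
\end{lemma}
\begin{proof}
The contribution of $(1-\eta)m$ is smooth on $(-\delta,\delta)$, with all derivatives bounded by multiples of $M$. For $\eta m$ we may, up to another such function, replace either kernel by $\eta_0J$, where $\eta_0$ is a cutoff equal to $1$ near $0$. The Fourier transform of $\eta_0J$ is a classical symbol with principal part
\[
 -2i\,\Gamma(p)\sin(\pi p/2)\operatorname{sgn}(\omega)\,|\omega|^{-p}.
\]
So convolution with $\eta_0J$ is a pseudodifferential operator of order $-p$, and it is elliptic unless $p$ is an even integer.
\end{proof}

We will also use that, for a finite measure $m\geq0$ on $\R$ and $0<\beta<1$,
\begin{equation}\label{eq:frostman}
 m\in\Z^{\beta-1}\text{ near }0\quad\Longleftrightarrow\quad m((t-\eps,t+\eps))\aleq\eps^\beta\text{ for $\eps>0$ and $t$ near }0 .
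\end{equation}
For ``$\Rightarrow$'', test $m$ with a nonnegative bump of width $\eps$, whose $B^{1-\beta}_{1,1}$ norm is $O(\eps^\beta)$. For ``$\Leftarrow$'', estimate $\Delta_j(\eta m)$ by summing over intervals of length $2^{-j}$. This second argument applies equally to signed measures dominated by $m$.

\begin{lemma}\label{la:far}
Under the normalization of order $\gamma$ the following hold.
\begin{enumerate}[(i)]
\item $T,\tilde T\in\OO^{p-1}$.
\item If $\gamma>1$, then $\tilde T\in\OO^\gamma$.
\item If \eqref{eq:slab} holds, then $T\in\OO^{p-1+\beta}$.
\item If $p$ is an even integer, then $T\in\OO^\mu$ for all $\mu$.
\item Let $\gamma>1$. Suppose that for some $\delta>0$ the set $\{|u|<\delta\}$ is contained, up to a null set, in a compact set of regular points near which $u\in\Z^\gamma$. Then $T\in\OO^\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Cauchy's estimates, $K(x-y)=\sum_kx^kK_k(y)$ for small $x$ and $|y|\ge1$, with $|\nabla^iK_k(y)|\le C_iC^{|k|}K(y)$. Therefore
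\[
 T=\sum_kx^k\,(J*m_k)(t),\qquad\tilde T=\sum_kx^k\,(\tilde J*\tilde m_k)(t).
\]
Here $m_k$ is the image of $1_D(1-\chi_0)K_k\,dy$ under $u$, and $\tilde m_k$ is the image of $(1-\chi_0)K_k\,dy$ under $U$. We have $|m_k|\le C^{1+|k|}m_0$ and $\int(1+|\tau|)^{p-1}dm_0<\infty$. The measure $\tilde m_k$ has mass at most $C^{1+|k|}$. As $\tilde J$ and its derivatives away from $0$ are bounded, the total mass can replace $M$ in Lemma~\ref{la:conv} for the kernel $\tilde J$.

Finite measures belong to $\Z^{-1}$, so Lemma~\ref{la:conv} gives (i). Together with \eqref{eq:frostman} it gives (iii). In case (iv), $J*m_k$ is a polynomial of degree at most $p-1$ with coefficients bounded by $C^{1+|k|}$.

For (ii), the density of $\tilde m_k$ is
\[
 \int_{\R^{n-1}}\big((1-\chi_0)K_k\big)(\Phi(y',\tau))\,\big(1+\partial_nw(y',\tau)\big)\,dy' .
\]
By (Z2) and (Z3), and because $w$ has compact support, its local $\Z^{\gamma-1}$ norm is at most $C^{1+|k|}$. Since $\gamma-1>\gamma-p$, Lemma~\ref{la:conv} applies. For (v), take $\eta$ supported in $(-\delta,\delta)$. A finite partition of unity, with $u$ used as a coordinate on each piece, shows in the same way that $\|\eta m_k\|_{\gamma-1}\le C^{1+|k|}$.
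\end{proof}

\subsection{Local improved regularity via differences}

Let $\sigma>0$ and $\kappa_0=\frac12\min\{\vartheta,1-\vartheta\}$.

\begin{proposition}\label{pr:gain}
Assume the normalization of order $\gamma\ge1$, and let $\mu>0$ satisfy $\mu+\sigma>\gamma$. Suppose that $f,g$ are locally $\Z^\mu$ and that $T,\tilde T\in\OO^{\min\{\mu,\gamma\}}$. Then $u\in\Z^{\gamma+\kappa}$ near $0$, where $\kappa=\min\{\kappa_0,\mu+\sigma-\gamma\}$.
\end{proposition}
\begin{proof}
The number $\gamma+\kappa-\sigma$ is at most $\mu$ and less than $\gamma$. By \eqref{eq:hodograph}, \eqref{eq:compose} and (Z3),
\begin{equation}\label{eq:Nreg}
 \NN(w)\in\Z^{\gamma+\kappa-\sigma}\quad\text{near }0 .
\end{equation}
For $\gamma=1$ we only need that $\Phi$ is Lipschitz in place of (Z3). If the exponent is nonpositive, boundedness of $R$ suffices.

Let $\gamma_*=\gamma$ if $\gamma>1$, and $\gamma_*=\vartheta$ if $\gamma=1$. Then $\gamma_*$ is admissible, and $\lambda=\gamma+\kappa-\gamma_*\in(0,1)$. The operator $\NN$ commutes with translations, so \eqref{eq:Nweak} gives, for $y\in\R^n$,
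\[
 \LL_b(\delta_yw)=\delta_y\NN(w),\qquad b=\int_0^1K\big(\hat h+d(w+r\delta_yw)\,e_n\big)\,dr .
\]
By \eqref{eq:binomial} and the smallness of $w$, we have $\|b-1\|_{\A_{\gamma_*}}\le\eps_1$ uniformly in $y$. Let $\zeta$ be a cutoff with small support which equals $1$ near $0$. Theorem~\ref{th:model}(iii), \eqref{eq:Nreg} and (Z1) give, for small $y$,
\[
 \|\zeta\delta_yw\|_{\gamma_*}\aleq\|\zeta\delta_y\NN(w)\|_{\gamma_*-\sigma}+\|\delta_yw\|_{\gamma_*-\kappa}\aleq|y|^\lambda .
\]
Hence $\|\delta_y(\zeta w)\|_{\gamma_*}\aleq|y|^\lambda$, and $\zeta w\in\Z^{\gamma+\kappa}$ by (Z1). Finally $u=(\Phi^{-1})_n$ near $0$, and (Z3) applies.
\end{proof}

\section{Analyticity: translating along the level sets}\label{s:analytic}

In this section $\sigma$ may have either sign.

\begin{proposition}\label{pr:analytic}
The conclusion of Theorem~\ref{th:analytic} holds if, in addition to its hypotheses, $u\in\Z^{\gamma_1}$ near $x_0$ for some $\gamma_1>1$.
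\end{proposition}
\begin{proof}
If $\sigma>0$, let $\mu=\min\{p-1,1\}$ and choose $\gamma$ with $1<\gamma<\min\{\gamma_1,\mu+\sigma\}$. If $\sigma\le0$, choose $1<\gamma<\min\{\gamma_1,p-1\}$ and let $\mu=\gamma$. In both cases $\Z^\gamma\subset\Z^\mu\subset Y^\gamma$. We use the normalization of order $\gamma$, with $r$ so small that $w\in\Z^{\gamma_1}$. By Lemma~\ref{la:far}(i) and the analyticity of $f$, we have $R\in\OO^\mu$.

\emph{Step 1: a family of equations.} Let $\rho>0$ be small. Take $\chi\in C_c^\infty(B_{2\rho})$ equal to $1$ on $B_\rho$. Take $\zeta\in C_c^\infty(B_{3\rho})$ with $0\le\zeta\le1$, equal to $1$ on $B_{2\rho}$. For small $a\in\R^{n-1}\times\{0\}$ put
\[
 \Theta_a(\xi)=\xi+\chi(\xi)a,\qquad j_a=\det D\Theta_a=1+a\cdot\nabla\chi,\qquad w_a=w\circ\Theta_a .
\]
The diffeomorphism $\Theta_a$ does not change the last coordinate, so it preserves the weight $\tilde J'(h_n)$. Changing both variables in \eqref{eq:Nweak} gives
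\[
 \langle\NN(w),\varphi\circ\Theta_a^{-1}\rangle=\langle\LL_{b(a,w_a)}w_a,\varphi\rangle,
\]
where
\[
 b(a,v)=j_a(\xi)\,j_a(\xi+h)\int_0^1K\big(\hat h+a\,d\chi+r\,dv\,e_n\big)\,dr .
\]
On the other hand, $\Theta_a$ maps $B_{2\rho}$ onto itself and is the identity outside. So by \eqref{eq:hodograph},
\[
 \langle\NN(w),\varphi\circ\Theta_a^{-1}\rangle=\big\langle(1-\zeta)\NN(w)+\zeta j_aR(\xi+\chi a+w_ae_n,\xi_n),\varphi\big\rangle .
\]
Since also $(1-\zeta)(w_a-w)=0$, we conclude that $\G(a,w_a)=0$ for
\[
 \G(a,v)=\LL_{b(a,v)}v-\zeta j_aR(\xi+\chi a+ve_n,\xi_n)+(1-\zeta)\big(v-w-\NN(w)\big).
\]
Note that $(1-\zeta)\NN(w)=\NN(w)-\zeta R(\Phi,\xi_n)\in Y^\gamma$. By Theorem~\ref{th:model}(i), \eqref{eq:binomial} and \eqref{eq:compose}, the map $\G$ is holomorphic from a neighborhood of $(0,w)$ in $\C^{n-1}\times\Z^\gamma$ to $Y^\gamma$. To apply \eqref{eq:compose}, multiply the first argument of $R$ by a cutoff which is supported in $B_{4\rho}$ and equals $1$ on $\supp\zeta$.

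The derivative of $\G$ in $v$ at $(0,w)$ is
\[
 \mathcal T=1+\LL_{b_0}-\zeta V,\qquad b_0=K(\hat h+dw\,e_n),\qquad V=1+(\partial_{x_n}R)(\Phi(\xi),\xi_n).
\]
Here $\zeta V\in\Z^\mu$, and $1+\LL_{b_0}$ is invertible by Theorem~\ref{th:model}(ii). We show that $\mathcal T:\Z^\gamma\to Y^\gamma$ is invertible if first $r$ and then $\rho$ are small enough.

\emph{Step 2: invertibility for $\sigma>0$.} Since $\mu>\gamma-\sigma$, multiplication by $\zeta V$ is compact from $\Z^\gamma$ to $\Z^{\gamma-\sigma}$. So $\mathcal T$ is Fredholm of index $0$. Suppose $\mathcal Tv=0$. Theorem~\ref{th:model}(ii) with the exponent $\vartheta$, and the embedding $L^{n/\vartheta}\subset\Z^{-\vartheta}$, give
\[
 \|v\|_\infty\aleq\|v\|_\vartheta\aleq\|\zeta Vv\|_{-\vartheta}\aleq\|\zeta Vv\|_{L^{n/\vartheta}}\aleq\rho^\vartheta\|v\|_\infty .
\]
The constants do not depend on $\rho$, so $v=0$ for small $\rho$.

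\emph{Step 3: invertibility for $\sigma\le0$.} Now $p>2$, and $R$ is $C^1$ near $(0,0)$. Since $g=0$,
\[
 \partial_tR(0,0)=\int(1-\chi_0)\big(1_D\,J'(u)-\tilde J'(U)\big)K\,dy .
\]
The term with $\tilde J'$ is bounded independently of $r$. The rescaled solution satisfies $|u(y)|\ge|y|/4$ when $|y_n|\ge|y|/2$ and $|y|\le c/r$. So the term with $J'$ is at least $c'\int_2^{c/r}\tau^{-1-\sigma}d\tau$, which tends to $\infty$ as $r\to0$. Differentiating \eqref{eq:hodograph} in $\xi_n$ at $0$, where $\nabla w=0$, we get
\[
 |\partial_{x_n}R(0,0)+\partial_tR(0,0)|\le\|\NN(w)\|_{C^1}\aleq\|\NN(w)\|_{Y^\gamma}\aleq1 .
\]
Hence $V(0)<0$ for small $r$, and then $\zeta V\le0$ for small $\rho$.

For $\tau\in[0,1]$ let $W_\tau=1-\tau\zeta V\ge1$. Let $v\in\Z^\gamma$ be real and put $F=W_\tau v+\LL_{b_0}v$. The coefficient $b_0$ is positive and invariant under $(\xi,h)\mapsto(\xi+h,-h)$, and $\int[h]\,\nu(dh)<\infty$. Thus
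\[
 \LL_{b_0}v(\xi)=\int b_0(\xi,h)\,\big(v(\xi)-v(\xi+h)\big)\,\nu(dh)
\]
converges absolutely. Along a sequence $\xi_i$ with $v(\xi_i)\to\sup v$, its lower limit is nonnegative by dominated convergence. The same holds for $-v$, so
\begin{equation}\label{eq:maxp}
 \|v\|_\infty\le\|F\|_\infty\aleq\|F\|_{Y^\gamma}.
\end{equation}
We claim that also, uniformly in $\tau$,
\begin{equation}\label{eq:apriori}
 \|v\|_\gamma\aleq\|F\|_{Y^\gamma}+\|v\|_\infty .
\end{equation}
If $\sigma=0$, then $\ell_j\to\infty$, so $\|\zeta Vv\|_{Y^\gamma}\le\eps\|v\|_\gamma+C_\eps\|v\|_\infty$ for every $\eps>0$. Now \eqref{eq:apriori} follows from Theorem~\ref{th:model}(ii).

If $\sigma<0$, then $\nu$ has an integrable density, and
\[
 (W_\tau+\nu(\R^n))\,v=F+\nu*v-\LL_{b_0-1}v .
\]
Divide by $W_\tau+\nu(\R^n)\ge1$ and use (Z2). This gives
\[
 \|v\|_\gamma\le C\big(\|F\|_\gamma+\|\nu*v\|_\gamma+\|\LL_{b_0-1}v\|_\gamma\big)+C'\|v\|_\infty,
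\]
where $C$ depends only on $n$ and $\gamma$. Approximating $\nu$ in $L^1$ by test functions shows that $\|\nu*v\|_\gamma\le\eps\|v\|_\gamma+C_\eps\|v\|_\infty$. Moreover $\|\LL_{b_0-1}v\|_\gamma\aleq\|w\|_\gamma\|v\|_\gamma$. Both terms can be absorbed, which proves \eqref{eq:apriori}.

By \eqref{eq:maxp}, \eqref{eq:apriori} and the method of continuity, starting at $\tau=0$, the operator $\mathcal T$ is invertible on real functions. It is therefore invertible on complex ones as well.

\emph{Step 4: conclusion.} By the holomorphic implicit function theorem, the zeros of $\G$ near $(0,w)$ form the graph of a holomorphic map $a\mapsto v_a\in\Z^\gamma$. As $a\to0$ through real values, $w_a$ stays bounded in $\Z^{\gamma_1}$ and tends to $w$ uniformly. Hence $w_a\to w$ in $\Z^\gamma$, and so $w_a=v_a$ for small real $a$. Evaluation at $\xi=te_n$ with $|t|<\rho$ gives
\[
 w(a',t)=v_a(te_n).
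\]
The level set $\{u=t\}$ is the graph of $t+w(\cdot,t)$ near $0$. So $\Psi(a',t)=t+v_a(te_n)$ has the required properties, and these persist when the normalization is undone.
\end{proof}

\section{Proof of main results}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{th:schauder}]
By Lemma~\ref{la:far}(i), $T,\tilde T\in\OO^\mu$ for every normalization. Start with $\gamma=1$ and apply Proposition~\ref{pr:gain} repeatedly, each time normalizing the original solution at the order already reached. Each step raises $\gamma$ to $\min\{\gamma+\kappa_0,\mu+\sigma\}$. So $\mu+\sigma$ is reached after finitely many steps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:analytic}]
In case (a), Theorem~\ref{th:schauder} gives $u\in\Z^{1+sp}$ near $x_0$. So Proposition~\ref{pr:analytic} applies in both cases.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:criterion}]
Let $\mu=p-1+\beta$, so that $\mu+\sigma=1+sp+\beta$. Condition \eqref{eq:slab} is unaffected by normalization, apart from the constants.

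If \eqref{eq:slab} holds, then $T\in\OO^\mu$ and $\tilde T\in\OO^\gamma$ for every normalization of order $\gamma>1$, by Lemma~\ref{la:far}(ii) and (iii). Starting from Theorem~\ref{th:schauder}, finitely many applications of Proposition~\ref{pr:gain} give $u\in\Z^{\mu+\sigma}$ near $x_0$.

Conversely, let $u\in\Z^\gamma$ near $x_0$ with $\gamma=\mu+\sigma$, and normalize at this order. Then $\NN(w)\in\Z^\mu$. Put $x(t)=\Phi(te_n)$, a curve of class $\Z^\gamma$. By \eqref{eq:hodograph}, \eqref{eq:compose} and Lemma~\ref{la:far}(ii), the function $t\mapsto T(x(t),t)$ is $\Z^\mu$ near $0$.

Fix a small open interval $I\ni0$, and let $E=\{y\in D:u(y)\in I\}$. By Lemma~\ref{la:conv}, the part of $T$ coming from $D\setminus E$ lies in $\OO^\gamma$. With $k_y(t)=(1-\chi_0(y))K(x(t)-y)$ we conclude that
\begin{equation}\label{eq:Epart}
 t\mapsto\int_EJ(t-u(y))\,k_y(t)\,dy\quad\text{is $\Z^\mu$ near }0 .
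\end{equation}

We next replace $k_y(t)$ by $k_y(u(y))$. Choose a non-integer $\gamma'$ with $\max\{1,\mu\}<\gamma'<\gamma$. We claim that, uniformly in $c\in I$,
\begin{equation}\label{eq:commut}
 \big\|J(\cdot-c)\,(k-k(c))\big\|_{\Z^\mu(I)}\aleq\|k\|_{C^{\gamma'}(I)}.
\end{equation}
Expand $k-k(c)$ by Taylor's formula at $c$. The terms $J(t-c)(t-c)^i$ with $i\ge1$ are homogeneous in $t-c$ of degree at least $p>\mu$, so they lie in $\Z^\mu(I)$. The remainder $q\in C^{\gamma'}$ satisfies $|q^{(i)}(t)|\aleq|t-c|^{\gamma'-i}$ for $i<\gamma'$, while $|J^{(i)}(t-c)|\aleq|t-c|^{-i}$ for all $i$. By Leibniz' rule $J(\cdot-c)q\in C^{\gamma'}(I)$. This proves \eqref{eq:commut}.

Since $\|k_y\|_{C^{\gamma'}(I)}\aleq(1+|y|)^{-n-sp}$, we may integrate \eqref{eq:commut} over $E$ with $k=k_y$ and $c=u(y)$. Together with \eqref{eq:Epart} this shows that $J*m\in\Z^\mu$ near $0$. Here $m\ge0$ is the image under $u$ of the measure $1_E(y)\,k_y(u(y))\,dy$. By Lemma~\ref{la:conv}, $m\in\Z^{\beta-1}$ near $0$. By \eqref{eq:frostman}, $m((t-\eps,t+\eps))\aleq\eps^\beta$ for $t$ near $0$.

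On $E\setminus B_{3/2}$ we have $k_y(u(y))\approx(1+|y|)^{-n-sp}$. On $B_{3/2}$ we have $\partial_nu\ge\frac12$, so this ball contributes $O(\eps)$ to the integral in \eqref{eq:slab}. This proves \eqref{eq:slab} for small $\eps$, and for larger $\eps$ it is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:smooth}]
Let $\mathcal V$ be the open set of all regular points in case (i), and of the regular points with $u\in I$ in case (ii). By Theorem~\ref{th:schauder}, $u\in\Z^{1+sp}_{loc}(\mathcal V)$.

Suppose $u\in\Z^\gamma_{loc}(\mathcal V)$ with $\gamma>1$, and normalize at a point of $\mathcal V$. Then $T,\tilde T\in\OO^\gamma$ by Lemma~\ref{la:far}(ii), (iv) and (v). In case (ii) the hypothesis of (v) holds because the preimage of a compact subinterval of $I$ lies, up to a null set, in a compact subset of $\mathcal V$. Proposition~\ref{pr:gain} with $\mu=\gamma$ gives $u\in\Z^{\gamma+\kappa_0}_{loc}(\mathcal V)$. By induction $u\in C^\infty(\mathcal V)$.
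\end{proof}

\section{Fractional \texorpdfstring{$p$}{p}-harmonic functions: Proof of Corollary~\ref{co:harmonic}}\label{s:app}

By \eqref{eq:LOS}, $u\in C^{1,\alpha}_{loc}(\Omega)$, and $\Omega_*$ is the set of regular points. So (ii) follows from Theorem~\ref{th:schauder}, and the first assertion of (i) from Theorem~\ref{th:analytic}.

\begin{proof}[Proof of the second assertion of (i)]
The points near which $u$ is smooth form an open subset of $\{u=t_0\}\cap\Omega_*$. We show that this subset is also closed. Let $x_0\in\Omega_*$ be a limit of such points, and let $\Psi$ and $\rho$ be as in Theorem~\ref{th:analytic}. Then $\Psi$ is smooth on $B\times I$, for some real ball $B\subset\{|z|<\rho/2\}$ and some open interval $I\ni t_0$.

Let $\eta\in C_c^\infty(I)$ equal $1$ near $t_0$, and put $F_j(z,t)=\Delta_j(\eta\Psi(z,\cdot))(t)$, where $\Delta_j$ acts in $t$. These functions are holomorphic in $z$ and uniformly bounded. On $B\times\R$ they are $O(2^{-jN})$ for every $N$, after shrinking $B$. By the two-constants theorem there is $\theta\in(0,1)$, independent of $N$, such that
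\[
 |F_j(z,t)|\le C_N2^{-j\theta N}\qquad\text{for all complex }|z|<\rho/2\text{ and all }t .
\]
Hence $\Psi$ is smooth near $(0,t_0)$, and so $u$ is smooth near $x_0$.
\end{proof}

\begin{proof}[Proof of (iii)]
Let $(q_i)_{i\ge1}$ enumerate $\mathbb Q\cap[0,1]$. Choose $u_0\in C^\infty(\R^n;[0,1])$, with bounded derivatives of all orders, such that
\[
 u_0=0\ \text{ on }B_2,\qquad u_0=q_i\ \text{ on }\{2i+1\le|y|\le2i+2\}.
\]
Let $u$ minimize the integral of $|u(x)-u(y)|^pK(x-y)$ over $\R^{2n}\setminus(\R^n\setminus B_1)^2$, among functions equal to $u_0$ outside $B_1$. The direct method applies, since $u_0$ has finite energy. The minimizer is $(s,p)$-harmonic in $B_1$, and $0\le u\le1$ by truncation.

Suppose that $u\equiv c$ in $B_1$. Then
\[
 \int_{\R^n\setminus B_1}J(c-u_0(y))K(x-y)\,dy=0\qquad\text{for all }x\in B_1 .
\]
Letting $x\to\partial B_1$ forces $c=0$, but then the integral is negative. So $u$ is not constant in $B_1$, and $\Omega_*\ne\emptyset$.

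Finally, let $x_0\in\Omega_*$. Every neighborhood of $u(x_0)$ contains some $q_i$, and $\{u=q_i\}$ has positive measure. So \eqref{eq:slab} fails for every $\beta\in(0,1)$. By Theorem~\ref{th:criterion}, $u$ is not of class $\Z^\gamma$ near $x_0$ for any $\gamma>1+sp$.
\end{proof}

\end{document}
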